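# Non-uniqueness of solutions with prescribed long-time asymptotics for the quartic KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite energy solution of the quartic Korteweg–de Vries equation need not be determined by the free wave to which it scatters. For a dense set of final states in $H^1(\mathbb R)$ we construct a continuum of solutions with the same final state. The proof is based on a cubic interaction through which radiation changes the size of a soliton. We repeat this interaction at infinitely many scales and pass to the limit by means of uniform error estimates.

## 1. Introduction

In this paper we study the final state problem for real solutions of the quartic KdV equation
$$u_t+(u_{xx}+u^4)_x=0,\qquad (t,x)\in\mathbb R^2. \tag{1.1}$$
The Cauchy problem is globally well-posed in $H^1$ by Kenig–Ponce–Vega [8]. The scaling-critical space is $\dot H^{-1/6}$. Four is the only integer power that is both short range and mass-subcritical.

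Much is known about the long-time behavior. Hayashi–Naumkin [6] proved scattering for small data in weighted spaces; see also Masaki–Segata [14]. Tao [17] proved scattering for small data in $\dot H^{-1/6}$, and resolution into a soliton and a free wave for data close to a soliton in $H^1\cap\dot H^{-1/6}$. Koch–Marzuola [9] developed this theory in a critical Besov space.

Conversely, one may prescribe the asymptotics and look for the solution. For powers five and higher, the $H^1$ norm controls the critical norm and a contraction argument applies [1, 5]. For (1.1), Côte [1, 2] constructed solutions with large final states under decay assumptions, also in the presence of solitons.

This raises the question whether the asymptotics determine the solution in the energy space. They do for a finite sum of solitons, by Martel [10]. They also do for Schwartz solutions of the defocusing modified KdV equation, where the formulas of Deift–Zhou [4] recover the reflection coefficient. For free waves of (1.1) the question has, to our knowledge, remained open. Its analogue for mass-subcritical Schrödinger equations goes back to Nakanishi [15]. We show that for (1.1) the answer is negative, even for small solutions.

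### 1.1. Solitons and free waves

Let $S(t)=e^{-t\partial_x^3}$ and
$$M(u)=\int u^2,\qquad E(u)=\int \tfrac12u_x^2-\tfrac15u^5 .$$
For $c>0$, the symmetries
$$(g_{c,t_0,x_0}u)(t,x)=c^{1/3}u\big(c^{3/2}(t-t_0),\,c^{1/2}(x-x_0)\big)$$
preserve both (1.1) and the free equation. They multiply the $L^2$ norm by $c^{1/12}$. Let $Q>0$ be the even decaying solution of $Q''+Q^4=Q$, and set
$$Q_c(x)=c^{1/3}Q(c^{1/2}x),\qquad L=-\partial_x^2+1-4Q^3.$$
The solitons are $Q_c(x-ct)$. We use three known results.

**(A)** [8] Equation (1.1) is globally well-posed in $H^1$, higher regularity persists, and $M,E$ are conserved. Hence $\sup_t\|u(t)\|_{H^1}$ is bounded in terms of the norm at any one time.

The flow is also weakly continuous: if $u_n(t_0)\rightharpoonup u(t_0)$ in $H^1$, then the same holds at every time, and $u_n\to u$ locally uniformly on $\mathbb R^2$. This follows from the Arzelà–Ascoli theorem and uniqueness, since the space-time bounds of [8] pass to weak limits.

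**(B)** [18] The kernel of $L$ is spanned by $Q'$, and for some $\lambda>0$,
$$\langle Lw,w\rangle\ge\lambda\|w\|_{H^1}^2-\lambda^{-1}\big(\langle w,Q\rangle^2+\langle w,Q'\rangle^2\big).$$
If $\delta=\|u(0)-Q\|_{H^1}$ is small, then $u(t)$ stays $O(\delta)$-close in $H^1$ to the translates of $Q$ for all $t$.

**(C)** [11] If $\|u(0)-Q\|_{H^1}$ is small, there are $c_+(u)$ close to $1$ and a function $y(t)$ such that, as $t\to+\infty$,
$$\dot y(t)\to c_+,\qquad \|u(t)-Q_{c_+}(\cdot-y(t))\|_{H^1(x>t/10)}\to0 .$$

Throughout, "solution" means a global $H^1$ solution given by (A).

**Problem 1.1.** Given $u_+\in H^1$, find a solution $u$ with
$$\lim_{t\to+\infty}\|u(t)-S(t)u_+\|_{H^1}=0. \tag{1.2}$$

### 1.2. Main results

**Theorem 1.2.** *There is a dense set of $u_+\in H^1(\mathbb R)$ for which Problem 1.1 has a continuum of distinct solutions. These $u_+$ can be chosen with compactly supported Fourier transform.*

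The same construction shows that a soliton can dissolve completely into radiation.

**Theorem 1.3.** *For every $\delta>0$ there is a solution $u$ which satisfies (1.2) for some $u_+\in H^1$, and*
$$|u(t,x)-Q(x-t)|\le\delta\qquad\text{for }|t|+|x|\le1/\delta .$$

**Remark 1.4.** By (1.2), $M(u)=M(u_+)$ and $E(u)=\frac12\|u_+'\|_2^2$. So non-uniqueness occurs among solutions that are arbitrarily small in $H^1$.

**Remark 1.5.** Our final states are infinite sums of wave packets whose frequencies tend to zero and whose critical norms are all equal. We make no claim about final states in $\dot H^{-1/6}$ or in weighted spaces. Theorem 1.3 is consistent with (C), because its closeness is only local.

### 1.3. Notations

We write $\psi(x)=\int\hat\psi(k)e^{ikx}dk$ and $\langle f,h\rangle=\int fh$. Let $\mathcal D$ be the space of real $\psi$ with $\hat\psi\in C_c^\infty(\mathbb R\setminus\{0\})$. It is dense in $H^1$. A *packet* is a free wave $S(t)\psi$ with $\psi\in\mathcal D$. The symbol $O(|t|^{-\infty})$ means $O(|t|^{-n})$ for every $n$.

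We give the set of all solutions the metrizable topology of locally uniform convergence. By (A), the sets $\{u:\sup_t\|u(t)\|_{H^1}\le\Lambda\}$ are compact, and on them this topology is that of weak convergence at any fixed time.

### 1.4. Some discussion

By the reflection $u(t,x)\mapsto u(-t,-x)$, we may prescribe the asymptotics at $t=-\infty$. A soliton travels to the right and meets a sequence of packets coming from the right. Each packet multiplies its speed by nearly the same factor, larger than one. Followed backward in time, the soliton shrinks to nothing, so it leaves no trace in the asymptotic state. A small change in its position at one collision produces a large change at the next. This leaves one parameter free.

The first step (Section 2) is to show that a cubic form on linearized waves does not vanish. It is a counterpart, for radiation, of the inelasticity of two-soliton collisions proved by Martel–Merle [12].

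The second step (Section 3) gives estimates that are uniform in the length of the time interval. They adapt the weighted energy method of Martel–Merle–Tsai [13], which was used with free waves in [2].

The third step (Section 4) computes the outcome of one collision.

The fourth step (Section 5) links consecutive collisions by a shooting argument of Ważewski type; compare [3].

The last step (Section 6) passes to the limit. The general idea that an instability acting at infinitely many scales can destroy uniqueness is familiar from the work of Jia–Šverák [7] on the Navier–Stokes equations.

## 2. The linearized problem

In the frame $\xi=x-t$, the linearization of (1.1) at $Q$ is $\eta_t=\partial_\xi L\eta$. Put $\Omega(k)=k+k^3$. We need bounded solutions of the eigenvalue equation studied by Pego–Weinstein [16]:
$$(Le)'=i\Omega(k)e. \tag{2.1}$$

**Lemma 2.1.** *There is a solution $e(\xi,k)$ of (2.1), meromorphic in $|\operatorname{Im}k|<1/20$, such that, locally uniformly away from the poles and with all derivatives,*
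$$e=e^{ik\xi}+O(e^{-\xi/2})\ \ (\xi\ge0),\qquad e=\beta(k)e^{ik\xi}+O(e^{\xi/2})\ \ (\xi\le0). \tag{2.2}$$
*Moreover $\langle e,Q\rangle=0$. For real $k$ we have $e(\xi,-k)=\overline{e(\xi,k)}$ and $|\beta(k)|=1$. For large real $|k|$ there are no poles, and $\|e-e^{ik\xi}\|_\infty\lesssim|k|^{-1}$.*

*Proof.* The roots of $\mu-\mu^3=i\Omega$ are $\mu_0=ik$ and $\mu_\pm=-\frac{ik}2\pm(1+\frac34k^2)^{1/2}$. In the strip, $\pm\operatorname{Re}\mu_\pm\ge0.9$. With $a_j=\mu_j/(1-3\mu_j^2)$, the kernel
$$\mathcal G_k(\xi)=a_-e^{\mu_-\xi}\mathbf 1_{\xi>0}-\big(a_+e^{\mu_+\xi}+a_0e^{ik\xi}\big)\mathbf 1_{\xi<0}$$
satisfies $(\partial-\partial^3-i\Omega)\mathcal G_k=\delta'$. So it suffices to solve
$$e=e^{ik\xi}+\mathcal G_k*(4Q^3e). \tag{2.3}$$

Let $Y$ be the space of continuous functions with norm $\sup e^{-|\xi|/10}|f(\xi)|$. The integral operator in (2.3) is compact on $Y$ and analytic in $k$. For large real $k$ we have $\|\mathcal G_k\|_\infty\lesssim|k|^{-1}$, so it maps $Y$ to $L^\infty$ with norm $O(|k|^{-1})$. This proves the last assertion, and the analytic Fredholm theorem gives a meromorphic $Y$-valued solution.

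The asymptotics (2.2) and their $\xi$-derivatives are read off from (2.3). The $k$-derivatives follow from Cauchy's estimates, and the symmetry follows from uniqueness in (2.3). Next, $i\Omega\langle e,Q\rangle=-\langle e,LQ'\rangle=0$.

For real $k$, equation (2.1) shows that $|Le|^2+2\operatorname{Re}(i\Omega e\,\overline{e'})$ is independent of $\xi$. Its limit at $+\infty$ is $(1+k^2)(1+3k^2)$, and its limit at $-\infty$ is $|\beta|^2$ times this number. ∎

**Lemma 2.2.** *We have*
$$\lim_{k\to0}\langle e(\cdot,k),Q^2\rangle=-\frac19\int Q^2-\frac{\int Q\int Q^3}{3\int Q^2}<0 .$$

*Proof.* We use the following explicit functions (cf. [12]):
$$V_0=1+\tfrac13\Big(Q'\int_0^\xi Q^2-2Q^3\Big),\qquad V_1=-\tfrac13Q-\tfrac12\xi Q'.$$
Since $Q'^2=Q^2-\frac25Q^5$,
$$L\Big(Q'\int_0^\xi Q^2\Big)=-4Q^3+\tfrac{14}5Q^6,\qquad L(Q^3)=-8Q^3+\tfrac75Q^6 .$$
Thus $LV_0=1$. Differentiating $Q_c''+Q_c^4=cQ_c$ at $c=1$ gives $LV_1=Q$. We integrate by parts and use $\int Q^4=\int Q$ and $\int Q^5=\frac{10}7\int Q^2$ to obtain
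$$\langle V_0,Q\rangle=\tfrac16\int Q,\qquad \langle V_0,Q^2\rangle=-\tfrac19\int Q^2,$$
$$\langle V_1,Q\rangle=-\tfrac1{12}\int Q^2,\qquad\langle V_1,Q^2\rangle=-\tfrac16\int Q^3 .$$

Let $e=\sum_{j\ge m}k^je_j$ be the Laurent series in $Y$, with $e_m\neq0$. Then $(Le_j)'=i(e_{j-1}+e_{j-3})$ and $\langle e_j,Q\rangle=0$. By (2.2) on a small circle around $k=0$, as $\xi\to+\infty$ we have $Le_j\to0$ for $j<0$, and $Le_0\to1$. The solutions of $Lf=0$ in $Y$ are the multiples of $Q'$.

If $m\le-2$, it follows that $e_m=\alpha Q'$ and $e_{m+1}\in i\alpha V_1+\mathbb CQ'$. Then $\langle e_{m+1},Q\rangle=0$ forces $\alpha=0$, a contradiction. Hence
$$e=\alpha k^{-1}Q'+e_0+O(k),\qquad e_0\in V_0+i\alpha V_1+\mathbb CQ'.$$
The condition $\langle e_0,Q\rangle=0$ gives $i\alpha=2\int Q/\int Q^2$. Since $\langle Q',Q^2\rangle=0$, the formula follows. ∎

Let $\mathcal D_0$ consist of those $\psi\in\mathcal D$ for which $\operatorname{supp}\hat\psi$ contains no pole. For such $\psi$, define the real solution of the linearized equation
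$$\eta[\psi](t,\xi)=\int\hat\psi(k)e(\xi,k)e^{i\Omega(k)t}\,dk .$$
Let $\eta^-$ and $\eta^+$ be the free waves obtained on replacing $e$ by $e^{ik\xi}$ and by $\beta e^{ik\xi}$. Both have $L^2$ norm $\|\psi\|_2$, and $\eta^-(t,\xi)=(S(t)\psi)(\xi+t)$.

**Lemma 2.3.** *The functions $\eta=\eta[\psi]$ and $\eta_t$ are bounded in every $H^j$, and $\langle\eta,Q\rangle=0$. As $t\to\pm\infty$, both $\eta-\eta^\pm$ and $Q\eta$ are $O(|t|^{-\infty})$ in every $H^j$. The bounds are uniform under bounded translations of $\psi$.*

*Proof.* Let $\chi$ be smooth, equal to $0$ for $\xi\le0$ and to $1$ for $\xi\ge1$. By (2.2) and integration by parts in $k$,
$$\eta=\chi\eta^-+(1-\chi)\eta^++O\big((1+|t|)^{-\infty}\big).$$
Since $\Omega'\ge1$, non-stationary phase shows that both $\eta^\pm$ are $O(|t|^{-\infty})$ in $H^j(\xi>-t/2)$ as $t\to+\infty$, and in $H^j(\xi<|t|/2)$ as $t\to-\infty$. The lemma follows. ∎

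For $\psi\in\mathcal D_0$ and $a\in\mathbb R$, put $\psi_a=\psi(\cdot+a)$ and
$$\Gamma(a)=-\frac{72}{M(Q)}\iint Q^2\,\eta[\psi_a]^2\,\eta[\psi_a']\,d\xi\,dt .$$

**Proposition 2.4.** *There is $\psi\in\mathcal D_0$ with $\Gamma(0)>0$. The function $\Gamma$ is continuous and tends to $0$ at infinity.*

*Proof.* Set $\Sigma=k_1+k_2+k_3$ and $\mathcal V=\int Q^2\prod_{j=1}^3e(\xi,k_j)\,d\xi$. Integrating in $t$ and symmetrizing,
$$\Gamma(a)=-\frac{48\pi i}{M(Q)}\int\delta\Big(\sum_j\Omega(k_j)\Big)\,e^{ia\Sigma}\,\Sigma\,\mathcal V\prod_j\hat\psi(k_j)\,dk .$$
At a critical point of $\Sigma$ on the surface $\sum\Omega(k_j)=0$, all $|k_j|$ are equal, and hence zero. So $\Gamma$ is continuous and decays by non-stationary phase.

Suppose that $\Gamma(0)=0$ for all $\psi\in\mathcal D_0$. By polarization and complex linearity, $\Sigma\mathcal V$ then vanishes on the surface wherever no $k_j$ is zero or a pole.

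By Lemma 2.2, fix a small $k_1\ne0$ with $\langle e(\cdot,k_1),Q^2\rangle\neq0$. Let $k_2\to\infty$, and determine $k_3$ by $\sum\Omega(k_j)=0$. Then $k_2+k_3\to0$, and Lemma 2.1 gives
$$\Sigma\mathcal V\to k_1\langle e(\cdot,k_1),Q^2\rangle\ne0 .$$
This is a contradiction. Finally, $\Gamma$ changes sign with $\psi$. ∎

We fix this $\psi$, together with numbers $a_-<0$ and $\gamma>0$ such that
$$\Gamma(a_-)<\gamma<\Gamma(0). \tag{2.4}$$

## 3. Weighted energy estimates

Let $u$ be a solution and $W$ a packet, possibly zero. Put $z=u-W$ and $\nu(t)=\|W(t)\|_{C^3}$.

We use the standard modulation decomposition (see [13]). If $z$ is close in $H^1$ to $Q(\cdot-y_0)$, the implicit function theorem gives unique $(c,y)$ near $(1,y_0)$ with
$$z=Q_c(\cdot-y)+w,\qquad \langle w,Q_c(\cdot-y)\rangle=\langle w,Q_c'(\cdot-y)\rangle=0, \tag{3.1}$$
$$|c-1|+|y-y_0|\lesssim\big\|e^{-|x-y_0|/4}\big(z-Q(\cdot-y_0)\big)\big\|_2 . \tag{3.2}$$
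We call $y$ the *center* of $z$. By uniqueness, $(c,y)$ is continuous under weak convergence of such $z$. If $\nu\le1$, differentiating the orthogonality conditions gives
$$|\dot y-c|\lesssim\|e^{-|x-y|/4}w\|_2+\nu. \tag{3.3}$$

We choose a large absolute constant $K$, and then a small absolute constant $\alpha_1$. We work on intervals $[t_0,t_1]$ on which
$$|c-1|+\|w\|_{H^1}+\nu\le\alpha_1. \tag{3.4}$$
In particular $|\dot y-1|\le1/20$ there.

For $b\in\mathbb R$, let
$$\phi_b(t,x)=\tfrac2\pi\arctan e^{(x-t/2-b)/K},\qquad d_b(t)=y(t)-\tfrac t2-b,\qquad [f]_b^2=\int\phi_b(f_x^2+f^2).$$
We also allow $b=-\infty$, with $\phi_b=1$ and $d_b=+\infty$. Define
$$G=\tfrac15\big((W+z)^5-W^5\big)-W^4z,\qquad \mathcal F_{b,\mu}=\int\phi_b\Big(\tfrac12z_x^2+\tfrac\mu2z^2-G\Big),$$
$$\mathcal E=\|W\|_{H^4(x<0)}+\nu^3\|W\|_{H^2}Z+\nu^3Z^2+\nu Z^4,\qquad Z=\|z\|_{H^1(x>0)} .$$

**Lemma 3.1.** *Assume (3.4) and $|\mu-1|\le\frac12$. Then $\int|G-\frac15z^5|\lesssim\mathcal E$, and*
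$$\mathcal F_{b,\mu}(t)-\mathcal F_{b,\mu}(t_0)\lesssim\int_{t_0}^t\big(e^{-|d_b|/K}+\mathcal E\big).$$
*For $b=-\infty$, the same bound holds for the absolute value of the left side.*

*Proof.* By (A) we may assume that $u$ is smooth. Put
$$N=(W+z)^4-W^4,\qquad N_2=N-4W^3z,\qquad r=-(W^4)_x .$$
Then $\partial_zG=N$, $\partial_WG=N_2$, and $z_t+(z_{xx}+N)_x=r$. With $\phi=\phi_b$, integration by parts gives
$$\begin{aligned}\frac{d}{dt}\mathcal F_{b,\mu}={}&-\int\phi_x\Big(\tfrac12(z_{xx}+N)^2+z_{xx}^2+\tfrac{3\mu}2z_x^2\Big)\\&-\int\big(\tfrac14\phi_x-\tfrac12\phi_{xxx}\big)(z_x^2+\mu z^2)\\&+\int\phi_x\Big(z_xN_x+\mu zN+(\tfrac12-\mu)G\Big)\\&+\int\phi\Big(z_xr_x+(\mu z-N)r-(W_t+\mu W_x)N_2\Big).\end{aligned}$$
We have $|\phi_{xxx}|\le K^{-2}\phi_x$ and, by (3.4),
$$|z_xN_x|+|zN|+|G|\lesssim\big(\alpha_1+e^{-|x-y|/2}\big)(z_x^2+z^2). \tag{3.5}$$
So the third line is absorbed by the second, up to $C\sup_x(\phi_xe^{-|x-y|/2})\lesssim e^{-|d_b|/K}$.

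In the last line, $|N|\lesssim|z|$, $|N_2|\lesssim W^2z^2+z^4$, and $\|r\|_{H^1}\lesssim\nu^3\|W\|_{H^2}$. The region $x<0$ contributes the first term of $\mathcal E$, and $x>0$ contributes the others. The same splitting applies to $|G-\frac15z^5|\lesssim|W|^3z^2+|W|z^4$. For $b=-\infty$, only the last line is present. ∎

**Lemma 3.2.** *Assume (3.4) and $d_b(t_0)\ge0$. Then*
$$|c(t)-c(t_0)|+[w(t)]_b^2\lesssim[w(t_0)]_b^2+e^{-d_b(t_0)/K}+\mathcal E(t_0)+\mathcal E(t)+\int_{t_0}^t\mathcal E .$$

*Proof.* Let $R=Q_c(\cdot-y)$ and $I_\mu(c)=E(Q_c)+\frac\mu2M(Q_c)$, so that
$$I_\mu'(c)=\tfrac{\mu-c}{12}\,c^{-5/6}M(Q).$$
Insert (3.1) in $\mathcal F_{b,\mu}$. Up to $O(e^{-d_b/K})$, the term linear in $w$ is $(\mu-c)\langle R,w\rangle=0$. Hence
$$\mathcal F_{b,\mu}=I_\mu(c)+\tfrac12\int\phi_b(w_x^2+\mu w^2-4R^3w^2)+O\big(\alpha_1[w]_b^2+e^{-d_b/K}+\mathcal E\big).$$

Apply (B) to $\phi_b^{1/2}w$, using $0\le\partial_x\phi_b\le\phi_b/K$. If $K$ is large and $|\mu-1|\le2\mu_0$, with $\mu_0$ a small absolute constant, the integral is at least $\lambda'[w]_b^2-Ce^{-d_b/K}$ for some $\lambda'>0$.

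We may assume $\alpha_1\ll\mu_0$. Choose $\mu=c(t_0)\pm\mu_0$, with the sign of $c(t)-c(t_0)$. Then $I_\mu(c(t))-I_\mu(c(t_0))\gtrsim|c(t)-c(t_0)|$. Since $\dot d_b\ge2/5$, Lemma 3.1 completes the proof. ∎

We say that a packet $W$ has *size* $A$ if, for all $t\le-1$,
$$\|W\|_{H^2}\le A,\qquad\|W(t)\|_{C^3}\le A|t|^{-1/2},\qquad\|W(t)\|_{H^4(x<0)}\le A|t|^{-51}.$$
Every packet has some finite size, by stationary and non-stationary phase.

**Proposition 3.3.** *There is $\alpha_2>0$, and for each $A$ a time $T_A$, the same for all $A\le1$, with the following property. Let $W$ have size $A$, let $t_0<t_1\le-T_A$, and suppose that*
$$\delta:=\|z(t_0)-Q(\cdot-y_0)\|_{H^1}\le\alpha_2,\qquad[z(t_0)]_0\le|t_0|^{-1/3},\qquad y(t_0)<\tfrac34t_0 .$$
*Then (3.4) holds up to the first time at which $y(t)=\frac34t$ or $t=t_1$. On this interval, with absolute implicit constants,*
$$\mathcal E(t)+\int_{t_0}^t\mathcal E\lesssim\rho(t)^2,\qquad|c(t)-1|+\|w(t)\|_{H^1}\lesssim\delta+\rho(t), \tag{3.6}$$
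*where $\rho(t)=[z(t_0)]_0+A^4|t|^{-1/2}+A^{1/2}|t|^{-25}+e^{t/(8K)}$.*

*Proof.* The function $\rho$ is increasing, and $\rho(t)\le2|t|^{-1/3}$ if $T_A$ is large. We bootstrap (3.4) together with $[z(t)]_0\le C_1\rho(t)$.

For $t<0$ we have $Z\le2[z]_0$. Therefore
$$\mathcal E(t)+\int_{t_0}^t\mathcal E\lesssim\Big(1+C_1+C_1^2A^3|t|^{-1/2}+C_1^4A|t|^{-1/6}\Big)\rho(t)^2\lesssim C_1\rho(t)^2,$$
provided $T_A$ is large in terms of $A$ and $C_1$.

Since $d_0\le t/4$, estimate (3.5) gives
$$\big|\mathcal F_{0,1}-\tfrac12[z]_0^2\big|\le\tfrac14[z]_0^2+Ce^{t/(4K)} .$$
Lemma 3.1 now yields $[z(t)]_0^2\lesssim C_1\rho(t)^2$. This improves the bootstrap bound if $C_1$ is a large absolute constant.

Lemma 3.2 with $b=-\infty$ gives the second estimate in (3.6). That estimate improves (3.4) if $\alpha_2$ is small and $T_A$ is large. ∎

## 4. One collision

For small $\varepsilon>0$, put $P(t)=\varepsilon S(t)\psi$ and $T=\varepsilon^{-1/10}$. We call a solution $U$ *incoming with offset* $a\in[a_-,0]$ if
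$$\inf_y\|U(t)-P(t)-Q(\cdot-y)\|_{H^1}=O(|t|^{-1/2})\quad\text{as }t\to-\infty, \tag{4.1}$$
$$\|U(-T)-Q(\cdot+T-a)\|_{H^1}\le\varepsilon^{1/2}. \tag{4.2}$$
The constant in (4.1) may depend on $U$. Since $\|P(t)\|_\infty\to0$,
$$M(U)=M(Q)+\varepsilon^2\|\psi\|_2^2,\qquad E(U)=E(Q)+\tfrac12\varepsilon^2\|\psi'\|_2^2 . \tag{4.3}$$

**Proposition 4.1.** *As $\varepsilon\to0$, uniformly over incoming solutions,*
$$c_+(U)=1+\varepsilon^3\Gamma(a)+o(\varepsilon^3).$$

*Proof.* **Before the collision.** By (4.2), (B) and (3.3), the center of $U$ lies to the left of $\frac9{10}t$ for $t\le-T$. The center of $U-P$ differs from it by $O(\varepsilon^{1/2})$.

Apply Proposition 3.3 with $W=P$, which has size $O(\varepsilon)$, and let $t_0\to-\infty$. We obtain, for some $a'=a+O(\varepsilon^{1/2})$,
$$\|U(-T)-P(-T)-Q(\cdot+T-a')\|_{H^1}\lesssim\varepsilon^3 .$$

**During the collision.** In the variable $\xi=x-t-a'$, write
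$$U=Q+v,\qquad v=\varepsilon\eta+h,\qquad\eta=\eta[\psi_{a'}].$$
By Lemma 2.3, $\|h(-T)\|_{H^1}\lesssim\varepsilon^3$. We have $h_t=\partial_\xi(Lh-J'(v))$, where $J(v)=2Q^2v^3+Qv^4+\frac15v^5$ and $J'$ is its derivative in $v$. Thus, for any $\tilde\eta=\eta[\tilde\psi]$,
$$\frac d{dt}\langle L\tilde\eta,h\rangle=\langle\tilde\eta_t,J'(v)\rangle. \tag{4.4}$$

Conservation of $E+\frac12M$ says that $\frac12\langle Lv,v\rangle-\int J(v)$ is constant. So is $\langle L\eta,\eta\rangle$. Together with (4.4), this gives
$$\frac d{dt}\Big(\tfrac12\langle Lh,h\rangle-\int\big(J(v)-J(\varepsilon\eta)\big)\Big)=-\varepsilon\langle\eta_t,J'(v)-J'(\varepsilon\eta)\rangle .$$

Let $H$ be the supremum of $\|h\|_{H^1}$ over an interval $[-T,t]\subset[-T,T]$, and assume $H\le\varepsilon$. The last identity gives $\langle Lh,h\rangle\lesssim\varepsilon^2TH$. By (4.3),
$$2\langle h,Q\rangle=\varepsilon^2\|\psi\|_2^2-\|\varepsilon\eta+h\|_2^2, \tag{4.5}$$
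which is $O(\varepsilon^2)$.

Write $h=pQ'+h^\perp$ with $h^\perp\perp Q'$. By (B), $\|h^\perp\|_{H^1}^2\lesssim\varepsilon^4+\varepsilon^2TH$. The equation for $h$ gives $|\dot p|\lesssim\|h^\perp\|_2+\varepsilon^2$. Hence $H^2\lesssim T^2(\varepsilon^4+\varepsilon^2TH)$. Since $\varepsilon^2T^3\ll\varepsilon$, a continuity argument shows that
$$\sup_{|t|\le T}\|h(t)\|_{H^1}\lesssim\varepsilon^2T^3. \tag{4.6}$$

Now take $\tilde\psi=(1-\partial^2)^{-1}\psi_{a'}$ in (4.4). Then $\tilde\eta_t=\eta[\psi_{a'}']$, and $L\tilde\eta(T)=\eta(T)+O(T^{-\infty})$ by Lemma 2.3. Also $J'(v)=6\varepsilon^2Q^2\eta^2+O_{L^2}(\varepsilon^3T^3)$. Integrating,
$$\langle\eta(T),h(T)\rangle=-\tfrac1{12}M(Q)\,\varepsilon^2\Gamma(a')+O(\varepsilon^3T^4).$$
Since $\|\eta(T)\|_2=\|\psi\|_2+O(T^{-\infty})$, formula (4.5) becomes
$$\langle h(T),Q\rangle=\tfrac1{12}M(Q)\,\varepsilon^3\Gamma(a')+O(\varepsilon^4T^6). \tag{4.7}$$

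**After the collision.** Decompose $U$ as in (3.1), with $W=0$. By Lemma 2.3 and non-stationary phase, $\eta(T)$ is $O(T^{-\infty})$ in $H^1(x>0)$. So (3.2) and (4.6) give
$$|c(T)-1|+|y(T)-T-a'|+[w(T)]_0\lesssim\varepsilon^2T^3 .$$
We expand the first orthogonality condition, using $\langle\partial_cQ_c,Q\rangle|_{c=1}=M(Q)/12$ and (4.7). The result is
$$c(T)=1+\varepsilon^3\Gamma(a')+O(\varepsilon^4T^6).$$
Lemma 3.2 with $b=0$ gives $|c(t)-c(T)|\lesssim\varepsilon^4T^6$ for all $t\ge T$. Since $c(t)\to c_+$ by (C), and $\varepsilon T^6\to0$, the proof is complete. ∎

From now on $\varepsilon$ is fixed and sufficiently small, and
$$c_*=(1+\gamma\varepsilon^3)^{-1}<1.$$
By (2.4) and Proposition 4.1,
$$c_*c_+(U)<1\ \text{ if }a=a_-,\qquad c_*c_+(U)>1\ \text{ if }a=0. \tag{4.8}$$

## 5. Passage to the next scale

For a packet $W$ and a large negative $s$, let $\mathcal K(W,s)$ be the set of solutions with
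$$u(s)=W(s)+Q(\cdot-y)+w,\qquad|y-s|\le|s|/8,\qquad\|w\|_{H^1}\le|s|^{-2/5}.$$
Let $\mathcal K^\pm(W,s)$ be the subsets given by $y=s\pm|s|/8$. These sets are compact, the sets $\mathcal K^\pm$ are disjoint, and they are joined by a path in $\mathcal K$.

Let $v_0=1+3\max\{k^2:k\in\operatorname{supp}\hat\psi\}$. Given a very negative $t_*$, we place a new collision at the point $(t_*,t_*)$ by setting
$$g=g_{c_*,t_*,t_*},\qquad W'=g^{-1}W+P,\qquad s'=\frac{t_*}{10v_0},\qquad t_0=t_*+c_*^{-3/2}s' .$$
Thus $t_0$ is the time that corresponds to $s'$ under $g$. If $W$ has size $A$, then $W'$ has a size $A'\lesssim A+1$ that is independent of $t_*$.

**Proposition 5.1.** *For each $A$ there is $S_A\ge T_A$ with the following property. Let $W$ have size $A$, let $s\le-S_A$, and let $\mathcal N,\mathcal N^\pm$ be open neighborhoods of $\mathcal K(W,s),\mathcal K^\pm(W,s)$. For all sufficiently negative $t_*$ there is a continuous function $\theta:g\mathcal K(W',s')\to[-2,2]$ such that:*

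1. *$\theta=\pm2$ on $g\mathcal K^\pm(W',s')$;*
2. *if $|\theta(u)|\le1$, then $u\in\mathcal N$, and $\|u(t)-W(t)\|_{H^1}\le2\|Q\|_{H^1}$ for $t\in[t_0,s]$;*
3. *if $\theta(u)=\pm1$, then $u\in\mathcal N^\pm$.*

*Proof.* Let $u\in g\mathcal K(W',s')$ and $z=u-W$. Then $z(t_0)$ is $O(\varepsilon)$-close to a translate of $Q$, with $|y(t_0)-t_0|\le|t_*|/50$.

By non-stationary phase, $P(s')=O(|s'|^{-\infty})$ in $H^1(x>v_0|s'|)$. So at time $t_0$, both $gP$ and the soliton are $O(|t_*|^{-\infty})$ in $H^1(x>\frac45t_*)$, whereas $\frac12t_0>\frac35t_*$. It follows that
$$[z(t_0)]_0\lesssim|t_*|^{-2/5}=o(|t_0|^{-1/3}).$$

Proposition 3.3 therefore applies on $[t_0,\tau]$, where $\tau$ is the first time at which $y(t)=\frac34t$ or $t=s$. There
$$\rho(t)\le|t_0|^{-1/3}+C_A|t|^{-1/2}. \tag{5.1}$$
Since $|\dot y-1|\le1/20$, we have $\tau\ge\frac9{10}t_*$.

Let $\bar y(t)=c_*^{1/2}\big(y(t_*+c_*^{-3/2}t)-t_*\big)$ be the center in the new coordinates, so that $|\dot{\bar y}-1|\le1/10$. Define
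$$a(u)=\bar y(-T)+T,\qquad\Theta(u)=\max\Big(-2,\min\Big(2,\frac{8(y(\tau)-\tau)}{|s|}\Big)\Big).$$
Both functions are continuous. Indeed, the center is weakly continuous in $u$ and uniformly Lipschitz in $t$, and it reaches the line $x=\frac34t$ with speed at least $19/20$. Note that $\Theta=2$ whenever this line is reached.

Set
$$\theta=-2\ \text{ if }a(u)<a_-,\qquad\theta=\Theta\ \text{ if }a_-\le a(u)\le0,\qquad\theta=2\ \text{ if }a(u)>0 .$$
On $g\mathcal K^\pm(W',s')$ we have $\pm a(u)\ge(\frac18-\frac1{10})|s'|-O(1)$, which gives property 1. The norm bound in property 2 follows from (3.4). It remains to prove the following.

**Claim.** *Let $t_*=t_k\to-\infty$, and let $u_k\in g_k\mathcal K(W_k',s_k')$ satisfy $a(u_k)\in[a_-,0]$. Along a subsequence $a(u_k)\to a$, and there is an incoming solution $U$ with offset $a$ such that, with $\bar c=c_*c_+(U)$:*

- *if $\pm(\bar c-1)>0$, then $\Theta(u_k)=\pm2$ for large $k$;*
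- *if $|\Theta(u_k)|\le1$ for all $k$, then $u_k$ converges to a point of $\mathcal K(W,s)$, which lies in $\mathcal K^\pm(W,s)$ if $\Theta(u_k)=\pm1$ for all $k$.*

Indeed, the first assertion and (4.8) show that, for all sufficiently negative $t_*$, we have $\Theta=-2$ where $a(u)=a_-$ and $\Theta=2$ where $a(u)=0$. So $\theta$ is continuous. The second assertion rules out a sequence of counterexamples to properties 2 and 3.

We prove the claim in three steps.

**Step 1. The weak limit.** Pass to a subsequence along which $a(u_k)\to a$, $u_k$ converges, and $g_k^{-1}u_k$ converges to a solution $U$. At each fixed time, $g_k^{-1}W\rightharpoonup0$. Thus (3.6) and (5.1) give (4.2).

Next apply Proposition 3.3 to $g_k^{-1}u_k$ and $W_k'$, starting at $s_k'$. The center in this application differs from $\bar y$ by $O(1)$, and $\bar y(t)\le\frac9{10}t$ for $t\le-T$. So for each fixed $t\le-\max(T,T_{A'})$ there is a bounded sequence $y_k$ with
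$$\|g_k^{-1}u_k(t)-W_k'(t)-Q(\cdot-y_k)\|_{H^1}\lesssim|s_k'|^{-2/5}+C_{A'}|t|^{-1/2}.$$
In the weak limit this gives (4.1). Hence $U$ is incoming.

**Step 2. Strong convergence.** Let $\bar U=g_{c_*,0,0}U$ and $z_k=u_k-W$. By the definition of $\mathcal K$ and by (4.3),
$$\mathcal F_{-\infty,\mu}(t_0)\to E(\bar U)+\tfrac\mu2M(\bar U).$$
For fixed $t$, this functional changes by $o(1)$ between the times $t_0$ and $t_k+t$, by Lemma 3.1, (3.6) and (5.1). Using two values of $\mu$, we see that the mass and energy of $z_k(t_k+t)$ tend to those of $\bar U$.

Weak convergence and convergence of the mass give convergence in $L^2$, and hence in $L^5$. Convergence of the energy then gives
$$z_k(t_k+t,\,t_k+\cdot)\to\bar U(t)\quad\text{in }H^1. \tag{5.2}$$

**Step 3. Propagation to time $\tau$.** Take $b=t_k/2$, so that $\phi_b(t_k+t,t_k+x)=\phi_0(t,x)$. By (C) and (5.2), the quantity $|c-\bar c|+[w]_b+e^{-d_b/K}$ at time $t_k+T'$ is as small as we please, if first $T'$ and then $k$ is large.

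Let $\delta>0$. By Lemma 3.2, (3.6) and (5.1), for a suitable $T'$ and all large $k$,
$$|c(t)-\bar c|+[w(t)]_b\le\delta+C_A|t|^{-1/2},\qquad t_k+T'\le t\le\tau. \tag{5.3}$$
Since $d_b\ge0$, we have $e^{-|x-y|/2}\lesssim\phi_b$. Integrating (3.3), and using that $\delta$ is arbitrary, we obtain
$$y(\tau)-\tau=(\bar c-1)(\tau-t_k)+o(|t_k|). \tag{5.4}$$

If $\bar c>1$, then (5.4) excludes $\tau=s$ for large $k$, so $\Theta=2$.

If $\bar c<1$, then (5.4) excludes $y(\tau)-\tau=|\tau|/4$, because $|\tau|+(\tau-t_k)=|t_k|$. So $\tau=s$ and $y(s)\to-\infty$, which gives $\Theta=-2$.

Finally, suppose $|\Theta(u_k)|\le1$ for all $k$. Then $\bar c=1$, $\tau=s$, and $y(s)=s+\Theta(u_k)|s|/8$. As $\phi_b(s,\cdot)\to1$ locally uniformly, (5.3) shows that the weak limit of $u_k(s)$ is within $C_A'|s|^{-1/2}$ of $W(s)+Q(\cdot-y)$ in $H^1$, where $y$ is a limit point of $y(s)$. This is at most $|s|^{-2/5}$ if $S_A$ is large. ∎

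## 6. Construction of the solutions

*Proof of Theorem 1.2.* Fix $\Psi_0\in\mathcal D$ and $0<c_0\le1$, and put $c_n=c_0c_*^n$.

**The packets.** Start with $W_0=S(t)\Psi_0$ and $g^{(0)}=g_{c_0,0,0}$. At step $n$ we have a packet $W_n$, a symmetry $g^{(n)}$ of scale $c_n$, and a number $s_n\le-S_{A_n}$. Here $A_n$ is a size of $\widetilde W_n=(g^{(n)})^{-1}W_n$. Put
$$\mathcal K_n=g^{(n)}\mathcal K(\widetilde W_n,s_n),\qquad\mathcal K_n^\pm=g^{(n)}\mathcal K^\pm(\widetilde W_n,s_n),$$
and let $\sigma_n$ be the time that corresponds to $s_n$ under $g^{(n)}$. For a value of $t_*$ chosen below, define, in the notation of Section 5,
$$g^{(n+1)}=g^{(n)}g,\qquad W_{n+1}=W_n+g^{(n+1)}P,\qquad s_{n+1}=s' .$$

Whatever these choices are, $\|W_{n+1}-W_n\|_{H^1}\lesssim c_n^{1/12}$. Hence $W_n$ converges to a free wave $W_\infty=S(t)\Psi$, with $\hat\Psi$ compactly supported, and
$$\|W_n-W_\infty\|_{H^1}\lesssim c_n^{1/12},\qquad\|u(\sigma_n)-W_\infty(\sigma_n)\|_{H^1}\lesssim c_n^{1/12}\quad(u\in\mathcal K_n). \tag{6.1}$$
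The constants here depend only on $\varepsilon$ and $\psi$. So all $\mathcal K_n$ lie in one compact set $\mathcal B=\{u:\sup_t\|u(t)\|_{H^1}\le\Lambda\}$, which is independent of the choices. We may also assume $\|W_n\|_2\le\Lambda$. Open sets are now taken relative to $\mathcal B$.

**The neighborhoods.** Choose a continuous function $\pi$ on $\mathcal B$ that equals $\pm2$ on $\mathcal K_0^\pm$. Let $\mathcal N_0^\pm=\{\pm\pi>1\}$, and let $\mathcal N_0$ be any open neighborhood of $\mathcal K_0$.

Given open sets $\mathcal N_n\supset\mathcal K_n$ and $\mathcal N_n^\pm\supset\mathcal K_n^\pm$, choose $t_*$ so that Proposition 5.1 applies and $\sigma_{n+1}<\sigma_n-1$. We obtain a continuous function $\theta_n$ on $\mathcal K_{n+1}$, which we extend to $\mathcal B$ by Tietze's theorem. By property 2, the points of $\mathcal K_{n+1}$ with $|\theta_n|\le1$ lie in the open set
$$\mathcal O_n=\Big\{u\in\mathcal B:\max_{\sigma_{n+1}\le t\le\sigma_n}|\langle u(t)-W_n(t),W_n(t)\rangle|<3\Lambda\|Q\|_{H^1}c_n^{1/12}\Big\}.$$

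Let $\mathcal N_{n+1}$ be the set of $u\in\mathcal B$ that satisfy the implications
$$|\theta_n(u)|\le1\ \Rightarrow\ u\in\mathcal N_n\cap\mathcal O_n,\qquad\theta_n(u)=\pm1\ \Rightarrow\ u\in\mathcal N_n^\pm .$$
It is open and contains $\mathcal K_{n+1}$. The sets $\mathcal N_{n+1}^\pm=\{\pm\theta_n>1\}$ are open and contain $\mathcal K_{n+1}^\pm$.

By the intermediate value theorem, every path in $\mathcal N_{n+1}$ from $\mathcal N_{n+1}^-$ to $\mathcal N_{n+1}^+$ contains a subpath in $\mathcal N_n\cap\mathcal O_n$ from $\mathcal N_n^-$ to $\mathcal N_n^+$. Start with a path in $\mathcal K_m$ joining $\mathcal K_m^-$ to $\mathcal K_m^+$, and descend to $n=0$. For every $q\in[-1,1]$ and every $m\ge1$ we find
$$u_m\in\mathcal K_m\cap\mathcal N_0\cap\mathcal O_0\cap\dots\cap\mathcal O_{m-1},\qquad\pi(u_m)=q .$$
Let $u^q$ be a limit point of $(u_m)$ in $\mathcal B$. Then $\pi(u^q)=q$, so the solutions $u^q$ are distinct.

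**The asymptotics.** Since $\Psi\in H^1$, we have $\|W_\infty(t)\|_\infty\to0$ as $t\to-\infty$. So (6.1) gives
$$M(u_m)\to\|\Psi\|_2^2,\qquad E(u_m)\to\tfrac12\|\Psi'\|_2^2 .$$

Let $t\in[\sigma_{n+1},\sigma_n]$. We have
$$\|u_m(t)-W_\infty(t)\|_2^2=M(u_m)-\|\Psi\|_2^2-2\langle u_m(t)-W_\infty(t),W_\infty(t)\rangle .$$
Since $u_m\in\mathcal O_n$ for $m>n$, this identity and (6.1) give
$$\limsup_{m\to\infty}\|u_m(t)-W_\infty(t)\|_2^2\le Cc_n^{1/12}. \tag{6.2}$$
By weak lower semicontinuity, $S(-t)u^q(t)\to\Psi$ in $L^2$ as $t\to-\infty$.

Interpolating (6.2) with the $H^1$ bound shows that $\limsup_m\|u_m(t)\|_\infty\to0$ as $t\to-\infty$. Since
$$\|\partial_xu_m(t)\|_2^2=2E(u_m)+\tfrac25\int u_m(t)^5,$$
we conclude that $\limsup_{t\to-\infty}\|\partial_xu^q(t)\|_2\le\|\Psi'\|_2$. Therefore $S(-t)u^q(t)\to\Psi$ strongly in $H^1$.

The solutions $u^q(-t,-x)$, for $q\in[-1,1]$, all solve Problem 1.1 with $u_+(x)=\Psi(-x)$. Finally, $\|\Psi-\Psi_0\|_{H^1}\lesssim c_0^{1/12}$, where $c_0$ is arbitrarily small and $\Psi_0$ ranges over a dense set. ∎

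*Proof of Theorem 1.3.* Take $\Psi_0=0$ and $c_0=1$ in the construction above. Let $\mathcal N_0$ be the set of $u\in\mathcal B$ for which some $y$ with $|y-s_0|\le|s_0|/8$ satisfies
$$\max_{|t|+|x|\le1/\delta}|u(s_0+t,y+x)-Q(x-t)|<\delta .$$
This set is open. By continuous dependence, it contains $\mathcal K_0$ if $|s_0|$ is large. The solution $u^0$ lies in its closure, so it satisfies the non-strict inequality for some $y$. Since $Q$ is even, the solution $u^0(s_0-t,y-x)$ has the required properties. ∎
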